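# Hodge filtrations on Vogan varieties and the cohomology of Rapoport–Zink spaces

Claude

*Autonomous unpublished manuscript*

## Introduction

### General motivation

Kottwitz's conjecture describes the cohomology of a basic Rapoport–Zink space through the local Langlands correspondence. It concerns discrete parameters and alternating sums. Many other representations contribute, among them the Speh representations. Such a representation is spread over several degrees, and it is paired with representations whose L-parameters differ from its own.

We compute this contribution, degree by degree, for the ladder representations of general linear groups. The cohomological degree turns out to be governed by a Hodge filtration on the variety of monodromy operators.

### Rapoport–Zink spaces

Let $F/\mathbb Q_p$ be any finite extension, and fix $\Lambda=\overline{\mathbb Q}_\ell\simeq\mathbb C$ with $\ell\ne p$. A basic datum of EL type for $GL_n(F)$ is given by integers $0\le p_\tau\le n$, indexed by the embeddings of $F$. It determines:

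- a tower $(\mathcal M_K)$ of dimension $d=\sum p_\tau(n-p_\tau)$, with reflex field $E$;
- an inner form $J_b$ of $GL_n(F)$ and a slope $\nu=\frac1n\sum p_\tau$;
- the representation $r_\mu=\bigotimes_\tau(\wedge^{p_\tau}\mathrm{std})^*$ of the L-group over $E$.

For an irreducible representation $\rho$ of $J_b$, put
$$\mathbf H^k(\rho)=\varinjlim_K H^{d+k}\big(R\Gamma_c(\mathcal M_K\hat\otimes\mathbb C_p,\Lambda)\otimes^L_{J_b}\rho\big)(d/2).$$
This is a finite length representation of $GL_n(F)\times W_E$. Its contragredient computes $R\mathrm{Hom}_{J_b}(R\Gamma_c,\rho^\vee)$.

### The Kottwitz conjecture

Assume that $F$ is unramified, that $J_b$ is either $GL_n(F)$ or anisotropic modulo its centre, and that $\mathrm{JL}(\rho)$ is supercuspidal with parameter $\varphi$. Fargues [Fa] proved that the supercuspidal part of $\sum(-1)^k\mathbf H^k(\rho)$ is then $\mathrm{JL}(\rho)\otimes(r_\mu\circ\varphi)$. This is the theorem we extend. We do not treat his second theorem, on $GU(3)$.

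### Precise statements

Index the irreducible representations $\sigma_i$ of $W_F$ so that $\sigma_{i+1}=\sigma_i|\cdot|$. To a semisimple parameter $\varphi=\bigoplus\sigma_i\otimes V_i$ attach its centralizer and its Vogan variety,
$$S=\prod GL(V_i),\qquad \mathbb V=\bigoplus\mathrm{Hom}(V_i,V_{i+1}).$$
The irreducible representations $\pi$ of $GL_n(F)$ with semisimplified parameter $\varphi$ correspond to the $S$-orbits $O_\pi\subset\mathbb V$. An orbit is described by a multiset of segments $[i,j]$.

Let $\mathscr M_\pi$ be the simple equivariant left $\mathscr D$-module of $IC(O_\pi)$. Let $\mathrm{gr}_m\mathscr M_\pi$, for $m\geq0$, be the graded pieces of its Hodge filtration, numbered from the first non-zero one. Let $P_\pi$ be the projective cover of $\pi$ in the block completed at $\varphi$. We write $H[\pi]=\mathrm{Hom}(P_\pi,H)$; its dimension is the Jordan–Hölder multiplicity of $\pi$ in $H$.

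Call $\rho$ a *ladder* if it satisfies two conditions:

- the members of its cuspidal support have supercuspidal Jacquet–Langlands transfer;
- no segment of its parameter is contained in another, and none is repeated.

The first condition is empty when $J_b=GL_n(F)$. We then get the ladders of [LM] and their products over distinct cuspidal lines. These include all discrete series and all Speh representations.

A ladder has an orbit $O_\rho\subset\mathbb V$, and the numbers $\nu\dim\sigma_i$ are integers. Define a character of $S$ by
$$\chi_\rho=\prod_i(\det V_i)^{\nu\dim\sigma_i}\cdot\prod_{[i,j]\text{ segment of }\rho}\frac{\det V_{i-1}}{\det V_{j+1}}.$$

**Theorem 1.** *Let $\rho$ be a ladder representation of $J_b$ with semisimplified parameter $\varphi$. Every constituent $\pi$ of $\mathbf H^k(\rho)$ has semisimplified parameter $\varphi$. For every $\pi$ with that parameter,*
$$\mathbf H^k(\rho)[\pi]\simeq\big(r_\mu\otimes\chi_\rho\otimes\mathrm{gr}_m\mathscr M_\pi\big)^S\qquad\text{if }k=\dim O_\rho-\dim O_\pi+2m,\ m\ge0,$$
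*and $\mathbf H^k(\rho)[\pi]=0$ for all other $k$. This is an isomorphism of Weil–Deligne representations. On the right, $W_E$ acts through $r_\mu\circ\varphi$, and the monodromy is multiplication by the function $N\mapsto dr_\mu(N)$ on $\mathbb V$.*

If $\varphi$ is irreducible, then $\mathbb V$ is a point and we recover Fargues's formula. In general each $\pi$ occurs in degrees of a single parity, so there is no cancellation in the alternating sum. The generic $\pi$ has $\mathscr M_\pi=\mathcal O_{\mathbb V}$, so it occurs only in degree $-\operatorname{codim}O_\rho$. Formula (8) below computes all the multiplicities from Lusztig's canonical basis. The theorem also holds, with the same proof, for local shtukas with several legs and arbitrary cocharacters.

One would like such a formula for every irreducible $\rho$. We do not obtain a closed formula in that generality. The next result shows that the formula above cannot be extended to all $\rho$.

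**Theorem 2.**

1. *Let $\rho$ be an irreducible representation of $GL_n(F)$. The partial Frobenii act semisimply on the $\rho$-part of the cohomology of all two-legged local shtuka spaces with $b=1$ if and only if $\rho$ is a ladder.*
2. *There are a datum with $J_b=GL_4(F)$ and irreducible $\rho,\pi$ such that $\pi$ occurs in two consecutive groups $\mathbf H^k(\rho)$.*

### A brief history

Shin [Sh] removed Fargues's restriction on $J_b$ and gave a recursion for alternating sums. Hansen, Kaletha and Weinstein [HKW] treated general groups without the Weil action. For irreducible parameters, concentration in the middle degree is due to Hansen [Han]; see also [AL].

Individual degrees beyond that case were computed by Boyer and Dat for the Lubin–Tate tower [Bo, Da], by Orlik for period domains [Or], and by Zou [Zo], following Nguyen, for parameters of Langlands–Shahidi type. Castro [Ca] conditionally treats parameters with $\mathbb V=0$. Theorem 1 allows monodromy and repeated $\sigma_i$ at the same time.

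### The approach

Fargues–Scholze [FS] and Zhu [Zh] predict that this cohomology is computed by coherent sheaves on the stack of parameters. For $GL_n$, Hansen and Mann [HM] prove the relevant equivalence under a compatibility with Eisenstein series, announced in joint work with Hamann. To keep our results unconditional, we prove directly the local form that we need.

Our main observation is that the coherent sheaf of a ladder is a shifted *line bundle on the Vogan variety*. Projective representations go to coherent Springer sheaves, and Saito's strictness theorem computes the Ext groups between the two.

The link between coherent Springer sheaves and $\mathscr D$-modules is due to Ben-Zvi, Chen, Helm and Nadler [BCHN]. Our weight estimates are of the kind used by Špenko–Van den Bergh [SV] and by Pădurariu–Toda.

### Description of the parts

Part I sets up the two categories, and Part II compares them. Part III contains the Hodge-theoretic computation and identifies the sheaf of a ladder. Part IV proves the two theorems.

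## Part I. Sheaves on $\mathrm{Bun}_n$ and parameters

### 1.1. Recollections

Let $X_n$ be the stack of $n$-dimensional Weil–Deligne representations. We write $\star$ for the spectral action of [FS] on $D(\mathrm{Bun}_n,\Lambda)$. We normalize it so that the tautological bundle raises degrees by one. This fixes the choice between the Langlands correspondence and its dual.

For a stratum $b$ we use the renormalized functors $i_{b!}$ and $i_b^*$, and the left adjoint $i_{b\sharp}$ of $i_b^*$. The trivial bundle is $b=1$.

**Fact A** ([FS], [HKW, Theorem 6.6.1]). A sheaf is compact if and only if it has finitely many non-zero stalks, all compact. The sheaf $i_{b\sharp}A$ is supported on the generizations of $b$. For $\pi$ irreducible, $\mathcal O(X_n)$ acts on $i_{b!}\pi$ through the semisimplified parameter of $\pi$.

**Fact B** ([HHS], [HI]; [HM, §4] for rational coefficients). Write $A_1*\dots*A_k=\mathrm{Eis}(A_1\boxtimes\dots\boxtimes A_k)$ for the normalized Eisenstein functor, with $A_1$ on the smallest subbundle.

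- The product is associative, and it preserves colimits and compact objects.
- Its support consists of iterated extensions of bundles in the supports of the factors.
- Bernstein–Zelevinsky duality $\mathbb D$ reverses the order of the factors.
- Suppose each factor lives on a semistable stratum. If the slopes weakly decrease, the product is $i_{b!}$ of a normalized parabolic induction. If they strictly increase, it is $i_{b\sharp}$ of the external product.

**Fact C** ([BH], [CS]). Each Bernstein component of the Gelfand–Graev representation $\mathcal W$ is finitely generated and projective. Its endomorphism ring is the Bernstein centre. Moreover $R\mathrm{Hom}(\mathcal W,\mathrm{Ind}_P^{G}-)=R\mathrm{Hom}(\mathcal W_M,-)$.

**Fact D** ([Han], [AL]). At an irreducible parameter $\sigma$, the tautological Hecke operator sends $i_{b!}\pi$ to $i_{b'!}\pi'\otimes\sigma$. Here $b'$ is basic and $\pi'$ is the transfer of $\pi$, in degree zero.

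**Fact E** ([Da, Théorème A]). Let $\pi$ be a discrete series representation and $R\Gamma_c$ the complex of the Lubin–Tate tower. Up to duals and a twist, the total cohomology of $R\mathrm{Hom}_{GL_n(F)}(R\Gamma_c,\pi)$ is the transfer of $\pi$ tensored with its L-parameter, *including the monodromy*.

Regard $\mathcal W$ as a sheaf through $i_{1!}$, and put $\mathrm{Wh}=R\mathrm{Hom}(\mathcal W,-)$. Let $c$ be the right adjoint of $a:\mathcal G\mapsto\mathcal G\star\mathcal W$. Put
$$\mathcal A=c\mathcal W,\qquad \mathcal K=\mathrm{cone}(\mathcal O\to\mathcal A).$$
The functor $c$ is linear over perfect complexes, and $ca=\mathcal A\otimes-$.

### 1.2. The local model

Fix $\varphi$, and let $Z$ be the completion of $\mathcal O(X_n)$ at $\varphi$. Let $\mathcal C_\varphi$ be the category of compact objects in the base change of $D(\mathrm{Bun}_n)$ to $Z$. By Fact A, Hom complexes between compact objects are finite over $\mathcal O(X_n)$. So base change agrees with completion, and $\mathcal C_\varphi$ is a full subcategory of $D(\mathrm{Bun}_n)$. From now on $\mathcal W$, $a$, $c$ and external products are completed.

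Let $\mathfrak s=\mathrm{Lie}\,S$ and put
$$Y=\{(x,N)\in\mathfrak s\times\mathbb V:[x,N]=0\}.$$
This is a complete intersection, because $S$ has finitely many orbits on $\mathbb V$.

Twist $\varphi$ by the unramified representation sending Frobenius to $1+x$, and add the monodromy $N$. This identifies $X_n\otimes Z$ with $[\operatorname{Spec}R/S]$, where $R=\mathcal O(Y)\otimes_{\mathcal O(\mathfrak s)^S}Z$. Indeed, by Hensel's lemma, a parameter over a $Z$-algebra splits canonically according to the $\sigma_i$.

Choose an ordered basis of each $V_i$. Let $T\subset S$ be the diagonal torus, and $\varepsilon_u$ the weight of a basis vector $u$. A *word* $t$ is a sequence in which each letter $i$ occurs $\dim V_i$ times. Equivalently, it is a total order on the basis vectors extending the given orders. We write $\lambda\le_t\kappa$ if $\kappa-\lambda$ is a sum of weights $\varepsilon_u-\varepsilon_v$ with $u$ before $v$.

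Let $B\subset S$ and $\mathbb V_t\subset\mathbb V$ consist of the operators sending each basis vector into the span of itself and the later ones. Write $\mathfrak b=\mathfrak t\oplus\mathfrak n$ for $\mathrm{Lie}\,B$. Then $\mathfrak b$ and $\mathbb V_t$ have weights $\le_t0$. For $\delta$ dominant, $V_\delta=\mathrm{Ind}_B^S\delta$ is irreducible, and we put $\mathcal G_\delta=R\mathrm{Hom}(V_\delta\otimes R,\mathcal G)$.

Let $R_t$ be the Koszul algebra of $[x,N]:\mathfrak b\times\mathbb V_t\to\mathbb V_t$, base changed to $Z$. Let $e_i(k)=V_i^{\otimes k}\star\mathcal W\in\mathcal C_{\sigma_i}$. By Fact D, it is the projective cover of the supercuspidal on the basic stratum of degree $k$. If $t$ lists the basis vectors $u_1,\dots,u_r$, with letters $i_1,\dots,i_r$, put
$$I_{t,\lambda}=e_{i_1}(\lambda_{u_1})*\dots*e_{i_r}(\lambda_{u_r}),\qquad \Delta_{t,\lambda}=R\,\mathrm{Ind}_B^S(R_t\otimes\lambda).$$
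We have $I_{t,0}=i_{1!}P_t$, where the $P_t$ are projective and generate the completed block.

### 1.3. Hecke operators and products

**Lemma 1.** *Let $M$ be a standard Levi subgroup, and $A$ a completed compact sheaf on $\mathrm{Bun}_M$ whose parameter lies over $\varphi$. Let $\mathcal V$ be a vector bundle on $X_n\otimes Z$. Decompose its restriction to $X_M$ as $\bigoplus\mathcal V_\theta$ under the centre of $\hat M$.*

*Then $\mathcal V\star\mathrm{Eis}A$ has a finite filtration with graded pieces $\mathrm{Eis}(\mathcal V_\theta\star A)$, the smaller $\theta$ giving subobjects. Every morphism of vector bundles lifts to a filtered morphism inducing the evident maps on graded pieces.*

*Proof.* The argument is that of [BG] and [Ham, Theorem 6.1]. First let $A$ be compact, and let $\mathcal V$ come from a representation $V$ of $GL_n^I$. By base change, $\mathcal V\star\mathrm{Eis}A$ is a direct image with compact supports from the stack of modifications $\mathcal E\dashrightarrow\mathcal E'$ at $I$ points, together with a flag in $\mathcal E$.

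Saturation gives a flag in $\mathcal E'$. Stratify by the change $\theta$ in its degrees. These degrees rise under specialization, and the strata are unions of components of the Hecke stack of the parabolic. On a stratum, integrate along the map that remembers the flagged bundle $\mathcal E'$ and the modification of graded bundles. This is the constant term functor of geometric Satake. It produces the Satake sheaf of $V_\theta$, compatibly with fusion [FS, Chapter VI]. The normalization of $\mathrm{Eis}$ absorbs the shift and twist. Excision now gives a $W_F^I$-equivariant filtration, natural in $V$ and $I$.

By the Peter–Weyl theorem, a morphism between such bundles on a component of $X_n$ is a sum of composites $V\to U\xrightarrow{w}U\to V'$. Here $U$ is a representation of $GL_n^I$, $w\in W_F^I$, and the outer maps are $GL_n$-linear. So every morphism lifts.

In particular $\mathrm{Eis}$ commutes with $\mathcal O(X_n)$, and hence with completion. Scalars in $Z$ lift, since they act on $A$. Finally, every vector bundle is a summand of one of those considered. Idempotents lift, because the filtered endomorphisms that vanish on graded pieces form a nilpotent ideal. ∎

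In particular, for a representation $V$ of $S$:

> **(1)** $V\star I_{t,\lambda}$ is filtered by the $I_{t,\lambda+\theta}$, for $\theta$ a weight of $V$, the lowest weight giving a subobject. The same holds for $V\otimes\Delta_{t,\lambda}$.

Subbundles of the trivial bundle have degree $\le0$. Hence:

> **(2)** $i_1^*I_{t,\lambda}=0$ unless $\lambda\le_t0$, and $(cI_{t,\lambda})_\delta=0$ unless $\delta\ge_t\lambda$.

**Lemma 2.** *The $I_{t,\lambda}$ generate $\mathcal C_\varphi$ as a thick subcategory.*

*Proof.* The subcategory they generate is stable under $V\star$, and any $A$ is a summand of $V\star V^*\star A$. So we need only consider degree zero. The stratum $b=1$ is generated by the $P_t$. The other strata are generated by products of sheaves of smaller rank, and we conclude by induction on $n$. ∎

## Part II. Comparison of the two categories

**Theorem 3.** *The functor $c$ is fully faithful on $\mathcal C_\varphi$, and its values are bounded complexes with coherent cohomology. Its image contains all coherent sheaves coming from $[Y/S]$. Moreover $cI_{t,0}\simeq\Delta_{t,0}$.*

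For a character $\lambda$ of $S$, we write $A\langle\lambda\rangle=\lambda\star A$.

### 2.1. Two letters

**Lemma 3.** *Let $\varphi=\sigma_i\oplus\sigma_j$ with $i\ne j$. Put $Q=e_i(0)*e_j(0)$, $Q'=e_j(0)*e_i(0)$ and $\alpha=\varepsilon_i-\varepsilon_j$.*

*(a) If $j\ne i\pm1$, then $Q\simeq Q'$ and $cQ\simeq R$.*

*(b) If $j=i+1$, then $Q\simeq\mathcal W$, $cQ\simeq R$ and $cQ'\simeq R/N$. There are triangles $Q'\to Q\to L$ and $L\langle\alpha\rangle\to Q\to Q'$.*

*Proof.* Let $k>0$. The sheaves $Q\langle k\alpha\rangle$ and $Q'\langle-k\alpha\rangle$ have the form $i_{b!}$, while $Q\langle-k\alpha\rangle$ and $Q'\langle k\alpha\rangle$ have the form $i_{b\sharp}$, all with $b\neq1$. Therefore
$$R\mathrm{Hom}(Q\langle k\alpha\rangle,Q')=0\qquad(k\ne0).\tag{3}$$
In case (a) we have $Q\simeq Q'\simeq\mathcal W$, and (3) gives the claim.

In case (b), $R=Z[N]/(zN)$ with $z=x_i-x_j$. The block is that of an affine Hecke algebra of $GL_2$ at a point of reducibility [BK]. Its indecomposable projectives are $Q$ and $Q'$. The Hom modules between them are free of rank one over $Z$, and generators $Q'\to Q\to Q'$ compose to $z$.

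Put $L=Q/Q'$, $L'=Q'/Q$ and $\bar Z=Z/z$. Then $R\mathrm{End}(L)=\bar Z$ and $R\mathrm{Hom}(L',L)=\bar Z[-1]$. The complexes killed by $R\mathrm{Hom}(Q',-)$ are generated by $L$, and symmetrically for $L'$.

Let $D$ be the indecomposable projective on the stratum of $\mathcal O(1/n)$. Subsheaves of colength one in $\mathcal O(1/n)$ are trivial. So $D'=V_i^*\star D$ and $D'\langle\alpha\rangle=V_j^*\star D$ both live on $b=1$. By the first paragraph,
$$R\mathrm{Hom}(Q',D')=0=R\mathrm{Hom}(Q,D'\langle\alpha\rangle).$$
Since $R\mathrm{End}(D)$ is a local ring in degree zero, $D'$ is a shift of $L$ and $D'\langle\alpha\rangle$ is a shift of $L'$.

By Fact E, the map $N:L\langle\alpha\rangle\to L$ is non-zero after applying $R\mathrm{Hom}(-,\mathrm{St})$, where $\mathrm{St}$ is the discrete series of the block. Hence $L\langle\alpha\rangle=L'[-1]$, which gives the second triangle. If $\mathrm{St}$ were the top of $Q'$, then $R\mathrm{Hom}(L,\mathrm{St})$ and $R\mathrm{Hom}(L'[-1],\mathrm{St})$ would lie in degrees $1$ and $-1$, and the map between them would vanish. So $Q=\mathcal W$, and $N$ generates $\mathrm{Ext}^1(L',L)$. Its cone is therefore $Q'/z$.

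By (3), $cQ'=R/N$. The complex $cL$ has only weights $k\alpha$ with $k\ge0$, and the cone of $N$ on it is $\bar Z$ in weight zero. So $cL=\bar Z[N]$. The first triangle now shows that $R\to cQ$ is an isomorphism. ∎

Suppose $t'$ is obtained from $t$ by exchanging consecutive vectors $u,v$ with letters $i,i+1$, and put $\alpha=\varepsilon_u-\varepsilon_v$. With brackets denoting iterated extensions, the two triangles give
$$I_{t,\lambda}\in[I_{t',\lambda},\ I_{t',\lambda+\alpha}[1],\ I_{t,\lambda+\alpha}],\tag{4}$$
$$I_{t',\lambda}\in[I_{t,\lambda},\ I_{t,\lambda+\alpha}[1],\ I_{t',\lambda+\alpha}[2]].\tag{5}$$
Exchanging distinct letters that are not of the form $i,i\pm1$ leaves $I_{t,\lambda}$ unchanged.

### 2.2. Leading terms

For a set $\Omega$ of dominant weights, let $\Gamma_\Omega\to\mathrm{id}$ be the coreflection onto the localizing subcategory generated by the $V_\delta\otimes R$ with $\delta\in\Omega$. This subcategory is the derived category of modules over the additive category of those bundles. So $\Gamma_\Omega$ is right t-exact. If the $\mathcal G_\delta$ for $\delta\in\Omega$ lie in degree zero, then the module they form determines $\Gamma_\Omega\mathcal G$.

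We write $\Gamma_{t,\lambda}$ when $\Omega=\{\delta\le_t\lambda\}$. The notation $\lambda\gg0$ means that $\lambda$ is large on all simple coroots of $S$. A family of complexes indexed by $\lambda$ is *negligible* if, for every $h$, it lies in $D^{\le-h}$ for $\lambda\gg0$.

**Lemma 4.** *Cut a word into consecutive blocks, giving a Levi subgroup $M$. Let $A$ be a sheaf on $\mathrm{Bun}_M$ of multidegree $\theta_0$. Let $\Omega$ consist of the dominant weights whose restriction to the centre of $\hat M$ is $\le\theta_0$. For $\mathcal V=V_\delta\otimes R$ with $\delta\in\Omega$, naturally in $\mathcal V$,*
$$\mathrm{Ext}^*(\mathcal V,c\,\mathrm{Eis}A)=\mathrm{Ext}^*(\mathcal V|_{X_M},c_MA).$$

*Proof.*  Apply Lemma 1 to $\mathcal V^*$. All graded pieces have multidegree $\ge0$, so only the piece of multidegree zero has a stalk at $b=1$. That stalk is parabolically induced, and Fact C applies. ∎

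**Lemma 5.** *(a) Cut $t$ into single letters and at most one pair of distinct letters. Let $\Omega$ be the set attached to this cut and to $\lambda$ in Lemma 4. Then $\Gamma_\Omega cI_{t,\lambda}\simeq\Gamma_\Omega\Delta_{t,\lambda}$.*

*(b) The cone of $\Gamma_{t,\lambda}\Delta_{t,\lambda}\to\Delta_{t,\lambda}$ is negligible.*

*Proof.* (a) We have $(\Delta_{t,\lambda})_\delta=C^*(\mathfrak n,V_\delta^*\otimes R_t\otimes\lambda)^T$, and both $\mathfrak n^*$ and $R_t$ have weights $\ge_t0$. So for $\delta\in\Omega$, only the part of $R_t$ fixed by the centre of $\hat M$ contributes. That part is the ring $R$ of $M$, or its quotient by $N$ when the pair is $(i+1,i)$. Lemmas 3 and 4 give the same module for $cI_{t,\lambda}$.

(b) Present $R$ as the Koszul algebra of $[x,N]$. One passes from $R$ to $R_t$ in two steps. First kill the linear forms $U_1=(\mathfrak s/\mathfrak b\oplus\mathbb V/\mathbb V_t)^*$. Then kill the odd generators $U_2=(\mathbb V/\mathbb V_t)^*$, which have become cycles. Thus $R_t$ has an exhaustive increasing $B$-stable filtration with graded pieces
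$$R\otimes\wedge^jU_1\otimes\mathrm{Sym}^kU_2\,[j+2k].$$
The weights of $U_1$ and $U_2$ are $\le_t0$. For $\lambda\gg0$, the pieces with $j+2k\le h+\dim S/B$ induce to bundles with weights $\le_t\lambda$. The remaining pieces induce into $D^{\le-h}$. ∎

### 2.3. One repeated letter

Here there is only one word, and we drop it from the notation.

**Lemma 6.** *Let $\varphi=\sigma\otimes V$ with $\dim V=m$. Assume that $\mathcal K$ vanishes at the non-isotypic parameters of dimension $n$. Then:*

- *$a$ is an equivalence from perfect complexes to $\mathcal C_\varphi$;*
- *for dominant $\lambda$, $cI_\lambda$ is a sheaf, built from the $V_\delta\otimes R$ with $\delta\le\lambda$;*
- *for $\lambda\gg0$, $cI_\lambda\simeq\Delta_\lambda$;*
- *for all $\lambda$, $cI_\lambda\in D^{[0,m^2]}$.*

*Proof.* The strata carrying $\varphi$ are indexed by the dominant $\lambda$. Each has one irreducible representation with this parameter, and $I_\lambda$ is a projective generator there. For two factors, the stratum $(k+1,k)$ has no other generization carrying the parameter. So $e(k)*e(k+1)\simeq e(k+1)*e(k)$.

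By (1) it follows that, for dominant $\lambda$, the sheaf $\wedge^jV\star I_\lambda$ is an iterated extension of sheaves $I_\kappa$. Here $\kappa$ is dominant, $\kappa\le\lambda+(1^j,0^{m-j})$, and equality occurs. Since $I_0$ is a sum of copies of $\mathcal W$, we obtain two consequences.

- The $V_\delta\star\mathcal W$ with $\delta\le\lambda$ generate the same thick subcategory as the $I_\delta$ with $\delta\le\lambda$ dominant.
- For dominant $\lambda$, each $(cI_\lambda)_\delta$ is a free $Z$-module in degree zero. In particular this holds for $\mathcal A_\delta$.

We now show that $\mathcal K=0$. The case $m=1$ is clear. In general $R_\delta\to\mathcal A_\delta$ is a map of finite free modules. By assumption it is invertible off the isotypic locus, which has codimension $m-1$. Taking determinants settles $m\ge3$.

Let $m=2$. Suppose $k$ is minimal with $\mathcal K_{(k,-k)}\ne0$; then $k\ge1$ by Fact C. Put $\lambda=(k,0)$. There is a triangle
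$$V_{(k-1,1)}\otimes R\to V_\lambda\otimes R\to\Delta_\lambda,$$
whose first term vanishes if $k=1$. Also $(\Delta_\lambda)_\delta=0$ for $\delta<\lambda$, and $(\Delta_\lambda)_\lambda=\Lambda[[\mathfrak t]]$.

By minimality of $k$, $(\mathcal A\otimes\Delta_\lambda)_\delta=0$ for $\delta<\lambda$. So $a\Delta_\lambda$ is supported on the stratum $\lambda$. Its stalk there is that of $V_\lambda\star\mathcal W$, which is projective. Thus $a\Delta_\lambda\simeq I_\lambda^{\oplus j}$ for some $j$, and $\mathcal K_{(k,-k)}$ is the cone of
$$\Lambda[[\mathfrak t]]=\mathrm{End}(\Delta_\lambda)\to\mathrm{End}(a\Delta_\lambda)=M_j(\Lambda[[\mathfrak t]]).$$
This $Z$-algebra map is generically bijective, so $j=1$. It then permutes the two coordinates of $\mathfrak t$, so it is bijective. This is a contradiction.

Hence $a$ is an equivalence, and for dominant $\lambda$ we have $cI_\lambda=\Gamma_\lambda cI_\lambda\simeq\Gamma_\lambda\Delta_\lambda$. The last term is $\Delta_\lambda$ for $\lambda\gg0$, because the filtration in Lemma 5(b) is finite here.

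For the last assertion, it suffices by (1) to bound $\mathrm{Wh}(I_\lambda)$ for all $\lambda$. Take $\kappa\gg0$. The cone of $I_\lambda\to V_\kappa^*\star I_{\lambda+\kappa}$ is an extension of sheaves $I_{\lambda'}$ with $\lambda'>\lambda$. Descending induction, started by (2), gives $\mathrm{Wh}(I_\lambda)\in D^{\ge0}$.

Next, $\mathrm{Wh}(I_\lambda)=R\mathrm{Hom}(\mathbb DI_\lambda,\mathbb D\mathcal W)$, which has the form $R\mathrm{Hom}(cI_{\lambda'},R)$ for the dual parameter. It lies in $D^{\le m^2}$, because $cI_{\lambda'}\in D^{\geq0}$ and $R$ is regular of dimension $m^2$. ∎

### 2.4. Arbitrary parameters

Let $\varphi$ be non-isotypic. By induction on $n$, the conclusions of Lemma 6 hold for its isotypic summands. Once we prove that $\mathcal K=0$ at every such $\varphi$, they also hold in dimension $n$.

Order the letters totally, with $i<i+1$. Let $t^+$ and $t^-$ be the increasing and the decreasing word. Every word lies on a path from $t^+$ to $t^-$ whose steps $t\to t'$ exchange an increasing pair of consecutive letters.

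**Step 1: the extreme words.** Let $M$ be the Levi subgroup of the isotypic decomposition, and $\mathrm{Eis}^\pm$ the products in the two orders. Since $S\subset\hat M$, both commute with each $V_\delta\star$.

By Lemma 3(b) and [Ze, Theorem 6.1], the product of the supercuspidals in increasing order has the generic representation as its unique irreducible quotient. Hence $\mathcal W\simeq\mathrm{Eis}^+\mathcal W_M$.

By (2) and Lemmas 4 and 6, $\mathcal K_\delta=0$ unless the central character of $V_\delta$ is strictly positive for $t^+$. So $a$ is fully faithful on complexes built from the $V_\delta\otimes R$ with a fixed central character. Lemma 6 now gives $I_{t^+,\lambda}=a\mathcal P$ with $\mathcal P$ perfect. For dominant $\lambda$, it also gives $\mathcal P=\Gamma_{t^+,\lambda}cI_{t^+,\lambda}$.

Next, $\mathrm{Wh}(\mathrm{Eis}^-A)=0$ whenever $A$ has non-zero multidegree. To see this, twist by $\prod(\det V_i)^{k_i}$, with $k_i/\dim\sigma_i$ increasing rapidly. Then $\mathcal W$ becomes a sheaf of the form $i_{b\sharp}$. On the support of the twist of $\mathrm{Eis}^-A$, the defining flag is part of the Harder–Narasimhan filtration. So that twist has a stalk at $b$ only if $A$ has multidegree zero.

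Consequently, for $\mathrm{Eis}^-$ the conclusion of Lemma 4 holds for every $\delta$. By Lemma 6, the $cI_{t^-,\lambda}$ are uniformly bounded. For $\lambda\gg0$, they are sheaves isomorphic to $\Delta_{t^-,\lambda}$.

**Step 2: uniform bounds.** Iterate (4) $k$ times. The last term is $I_{t,\lambda+k\alpha}$, and by (2) it contributes nothing to a given $\delta$ when $k$ is large. So a uniform bound for $t'$ gives one for $t$. Starting from $t^-$, we find $C$ such that
$$cI_{t,\lambda}\in D^{[-C,C]}\quad\text{for all }t,\lambda.$$
The same holds for $\mathcal A$, which is a summand of $cI_{t^+,0}$.

**Step 3: $\mathcal K=0$.** Define an exact functor
$$\Theta_\Omega(A)=\mathrm{cone}(\mathcal A\otimes\Gamma_\Omega cA\to cA).$$
It sends every $I_{t,\lambda}$ into $D^{\le2C}$. We claim that $\Theta_{t,\lambda}(I_{t,\lambda})$ is negligible for every $t$. For $t^+$ it vanishes by Step 1.

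Consider a step $t\to t'$. Let $\Omega$ be the set of Lemma 5(a) for the exchanged pair. It is the same for $t$ and $t'$, and it depends only on $\lambda$ modulo $\alpha$. By Lemma 5, the cone of $\Gamma_{t,\lambda}cI_{t,\lambda}\to\Gamma_\Omega cI_{t,\lambda}$ is negligible, and likewise for $t'$. So we may use $\Theta_\Omega$ for both words.

If the exchanged letters are not $i,i+1$, nothing more is needed. Otherwise iterate (5) $k$ times. This expresses $\Theta_\Omega(I_{t',\lambda})$ as an extension of finitely many negligible families and an object of $D^{\le2C-2k}$. Since $k$ is arbitrary, the claim follows.

Now take $t=t^-$, and consider
$$\Gamma_{t,\lambda}cI_{t,\lambda}\to\mathcal A\otimes\Gamma_{t,\lambda}cI_{t,\lambda}\to cI_{t,\lambda}\simeq\Delta_{t,\lambda}.$$
Both the second map and the composite have negligible cone. So $\mathcal K\otimes^L\Delta_{t^-,\lambda}$ is negligible.

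Suppose $\mathcal K\ne0$, and let $H$ be its top cohomology. Its central characters are bounded below, so $H/(N)\ne0$ by the graded Nakayama lemma. The sheaf $\Delta_{t^-,\lambda}$ is a finite faithful module over the noetherian ring $R/(N)$. Hence $H\otimes\Delta_{t^-,\lambda}\ne0$ for all $\lambda\gg0$, which contradicts negligibility. Thus $\mathcal K=0$.

The claim and Lemma 5 now give maps from a single complex to $cI_{t,\lambda}$ and to $\Delta_{t,\lambda}$, both with negligible cone. The two targets are uniformly bounded below. Truncating, we get
$$cI_{t,\lambda}\simeq\Delta_{t,\lambda}\qquad(\lambda\gg0).\tag{6}$$

**Step 4: full faithfulness and the image.** Fix $A\in\mathcal C_\varphi$. We show that
$$R\mathrm{Hom}(I_{t,\lambda},A)\to R\mathrm{Hom}(cI_{t,\lambda},cA)$$
is an isomorphism. For $t^+$ this holds by Step 1 and adjunction.

Suppose it holds for $t$. By (5), its cone for $I_{t',\lambda}$ equals its cone for $I_{t',\lambda+k\alpha}[2k]$. For large $k$ the source vanishes: after applying $\mathbb D$, the product is supported on bundles having a subbundle of very large degree. By Step 2, the target lies in degrees that tend to $+\infty$ with $k$. So the cone is zero, and $c$ is fully faithful by Lemma 2.

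The same induction shows that $cI_{t,\lambda}$ is an extension of perfect complexes and an arbitrarily connective complex. It therefore has coherent cohomology.

The image of $c$ is thick and stable under $V\otimes$. By (6) and Koszul resolutions on $S/B$, it contains every $\Delta_{t,\lambda}$. These generate the coherent sheaves on $[Y/S]$, by the following criterion [AG, §8.4]. Let $f$ be a proper representable map of quasi-smooth stacks. Direct images of perfect complexes generate if every singular codirection of the target is killed by the singular codifferential of $f$ at some preimage.

We apply this to the disjoint union of the stacks defined by the $R_t$. A singular codirection at $(x,N)$ is an element $N^*\in\bigoplus\mathrm{Hom}(V_{i+1},V_i)$ commuting with $x$ and $N$. Three commuting homogeneous operators preserve a homogeneous complete flag. For that flag, $N^*$ is orthogonal to $\mathbb V_t$, as the criterion requires.

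### 2.5. The trivial stratum

Let $\beta_t$ be the sum of the weights of $\mathbb V_t^*$. Every weight of $\wedge^\bullet\mathbb V^*$ is $\le_t\beta_t$. Let $\rho_S$ be half the sum of the positive roots of $S$.

For a bounded coherent complex $\mathcal H$, let $\mathrm{wt}(\mathcal H)$ be the finite set of weights of its derived fibre at the origin. Here $\mathcal H$ is regarded as a complex on the smooth space $\mathfrak s\times\mathbb V$.

**Lemma 7.** *(a) If $R\mathrm{Hom}(\mathcal H,\Delta_{t,\lambda})\ne0$, then $\lambda+\beta_t\le_t\xi$ for some $\xi\in\mathrm{wt}(\mathcal H)$.*

*(b) For all words $t,t'$, every element of $\mathrm{wt}(\Delta_{t',0})$ is $\le_t\beta_t$.*

*Proof.* (a) Put $\mathsf E=\wedge^\bullet(\mathbb V^*)$ and $\mathsf E_t=\wedge^\bullet(\mathbb V_t^*)$, with generators in degree $-1$. The derived fibre of $R\mathrm{Hom}_R(\mathcal H,R_t)$ at the origin of $\mathfrak b\times\mathbb V_t$ is a finite extension of shifts of complexes $R\mathrm{Hom}_{\mathsf E}(\xi,\mathsf E_t)$, for $\xi\in\mathrm{wt}(\mathcal H)$. Up to shift, such a complex is
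$$(\beta_t-\xi)\otimes\mathrm{Sym}\big((\mathbb V/\mathbb V_t)[-2]\big),$$
so its weights are $\ge_t\beta_t-\xi$.

The complex $R\mathrm{Hom}_R(\mathcal H,R_t)$ has finitely generated cohomology. It is therefore derived complete at the origin as a graded complex, and its weights satisfy the same bounds. Twist by $\lambda$ and apply $C^*(\mathfrak n,-)^T$.

(b) By the Koszul resolution, the fibre is built from the $R\,\mathrm{Ind}_B^S(\xi-\gamma)$. Here $\xi$ is a weight of $\wedge^\bullet\mathbb V^*$, and $\gamma$ is a sum of distinct positive roots. By Bott's theorem, the highest weights have the form $w\xi+w(\rho_S-\gamma)-\rho_S$. Since $\rho_S-\gamma$ is a weight of $V_{\rho_S}$, these are $\le_t\beta_t$. ∎

**Lemma 8.** *Let $A\in\mathcal C_\varphi$, and let $\Xi$ be a set of weights stable under adding positive roots of $S$. Then $A$ is left orthogonal to all $I_{t,\lambda}$ with $\lambda\in\Xi$ if and only if $cA$ is left orthogonal to all $\Delta_{t,\lambda}$ with $\lambda\in\Xi$.*

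*Proof.* Suppose one of the two conditions fails. Choose a failing $\lambda\in\Xi$ that is maximal under adding positive roots. For the $I$'s this is possible because $A$ has finite support; for the $\Delta$'s it is possible by Lemma 7(a).

By (1) and (6), for $\kappa\gg0$ we have $R\mathrm{Hom}(cA,V_\kappa^*\otimes\Delta_{t,\lambda+\kappa})\ne0$. This target is also filtered by members of the other family, with indices in $\Xi$. So the other condition fails too. ∎

*End of the proof of Theorem 3.* Let $\Xi$ be the set of non-zero sums of positive roots. By (2) and Lemmas 7 and 8, both $cI_{t,0}$ and $\Delta_{t,0}$ are left orthogonal to both families indexed by $\Xi$. By (1) and (6), both map to $V_\kappa^*\otimes\Delta_{t,\kappa}$ for $\kappa\gg0$, with cones built from these families. Each map therefore factors uniquely through the other, and the two objects are isomorphic. ∎

**Corollary 9.** *Let $\mathcal H$ be a coherent sheaf coming from $[Y/S]$. Suppose that, for every $t$, all elements of $\mathrm{wt}(\mathcal H)$ are $\le_t\beta_t$. Then $\mathcal H=c(i_{1!}A)$ for a complex $A$ of representations of $GL_n(F)$.*

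*Proof.* Write $\mathcal H=cA'$. By Lemmas 7 and 8, $A'$ is left orthogonal to all $I_{t,\lambda}$ with $\lambda\not\le_t0$. These generate the sheaves on every stratum $b\ne1$, by Lemma 2 applied to the Harder–Narasimhan factors. So $A'$ is supported on $b=1$. ∎

## Part III. Hodge modules on the Vogan variety

### 3.1. The Ext groups

We identify $\mathbb V$ with the locus $\{x=0\}\subset Y$. For a word $t$, consider the projective map
$$f:\widetilde{\mathbb V}=S\times^B\mathbb V_t\to\mathbb V,$$
and put $v_0=\dim\mathbb V$ and $\tilde v=\dim\widetilde{\mathbb V}$.

Stabilizers in $S$ are connected. So the decomposition theorem gives $\mathcal H^jf_+\mathcal O=\bigoplus_\pi\mathscr M_\pi\otimes H^j_{\pi,t}$ for vector spaces $H^j_{\pi,t}$. Put $n_{\pi,t}=\sum_j\dim H^j_{\pi,t}$.

The fibres of $f$ are open and closed in fixed loci of semisimple elements on Springer fibres. Their homology is therefore spanned by algebraic cycles [DLP].

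**Proposition 10.** *As $S$-equivariant $\mathcal O_{\mathbb V}$-modules,*
$$\mathrm{Ext}^k_R(\Delta_{t,0},\mathcal O_{\mathbb V})\simeq\bigoplus_{\operatorname{codim}O_\pi+2m=k}(\mathrm{gr}_m\mathscr M_\pi)^{\oplus n_{\pi,t}}.$$

*Proof.* The scheme $Y$ is the derived zero locus, in $\mathfrak s\times\mathbb V$, of the vector field given by the action. Likewise, before completion, $S\times^B\operatorname{Spec}R_t$ is that zero locus in $\mathfrak s\times\widetilde{\mathbb V}$. The map between them is induced by $df$.

Over $x=0$ both vector fields vanish. Base change therefore gives
$$\Delta_{t,0}\otimes_R^L\mathcal O_{\mathbb V}=Rf_*\Big(\mathrm{Sym}(\Omega_{\widetilde{\mathbb V}}[1])\otimes^L_{\mathrm{Sym}(f^*\Omega_{\mathbb V}[1])}\mathcal O\Big)=\bigoplus_{l\ge0}Rf_*\mathrm{Sym}^l(\mathbb L_f[1]),$$
where $\mathbb L_f=[f^*\Omega_{\mathbb V}\to\Omega_{\widetilde{\mathbb V}}]$. By Grothendieck duality,
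$$R\mathrm{Hom}_R(\Delta_{t,0},\mathcal O_{\mathbb V})=\bigoplus_{l\ge0}Rf_*(\omega_f\otimes K_l)[\tilde v-v_0-2l].\tag{7}$$
Here $K_l=[\wedge^lT_{\widetilde{\mathbb V}}\to\dots\to\mathrm{Sym}^lf^*T_{\mathbb V}]$, with the last term in degree zero.

The complex $Rf_*(\omega_f\otimes K_l)$ is the $l$-th graded piece of the filtered direct image $f_+\mathcal O$, computed by the Spencer resolution. By Saito's theorem [Sa, 5.3.1], this direct image is strict, and $\mathcal H^jf_+\mathcal O$ is a polarizable Hodge module of weight $\tilde v+j$. Hence the $j$-th cohomology of that graded piece is $\mathrm{gr}_l\mathcal H^jf_+\mathcal O$. This identification is canonical, so it is equivariant.

The Hodge structure $H^j_{\pi,t}$ occurs in the cohomology of a fibre of $f$. It is therefore of Tate type, of weight $\tilde v+j-\dim O_\pi$. In the indexing of (7), the filtration of $\mathscr M_\pi\otimes H^j_{\pi,t}$ thus begins at
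$$l_0=(\tilde v-\dim O_\pi)-\tfrac12(\tilde v+j-\dim O_\pi)=\tfrac12(\tilde v-\dim O_\pi-j).$$
So $\mathrm{gr}_m\mathscr M_\pi\otimes H^j_{\pi,t}$ appears in the summand $l=l_0+m$, in degree
$$j+2l+v_0-\tilde v=\operatorname{codim}O_\pi+2m.\qquad∎$$

**Lemma 11.** *We have $n_{\pi,t}=\dim\mathrm{Hom}(P_t,\pi)$. As $\pi$ varies, the vectors $(n_{\pi,t})_t$ are linearly independent.*

*Proof.* Let $\mathrm{Std}_N$ be the standard module of $N\in\mathbb V$. By Lemma 3(b), the discrete series attached to $[i,j]$ has the single word $(i,i+1,\dots,j)$. By the geometric lemma, $\dim\mathrm{Hom}(P_t,\mathrm{Std}_N)$ is the number of shuffles of the segments of $N$ that give $t$.

These shuffles are also the fixed points on $f^{-1}(N)$ of the torus scaling the segments. Since there is no odd cohomology,
$$\dim\mathrm{Hom}(P_t,\mathrm{Std}_N)=\dim H^*(f^{-1}N)=\sum_\pi n_{\pi,t}\dim IC(O_\pi)_N.$$
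The Kazhdan–Lusztig formula says that $[\mathrm{Std}_N:\pi]=\dim IC(O_\pi)_N$ ([CG, 8.6.23], transported to all blocks by [BK]). This matrix is unitriangular, which gives the first claim.

Segments are Lyndon words, so they are algebraically independent for the shuffle product. This gives the second claim. ∎

### 3.2. The sheaf of a ladder

For an irreducible representation $\rho$ of $GL_n(F)$, let $t_\rho$ be the word obtained by concatenating its segments in weakly decreasing order of their first letters. By the Langlands classification, $\rho$ is a quotient of $P_{t_\rho}$.

We use the following count. For any word $t$, consider the simple coroot attached to two consecutive occurrences of $i$. The value of $\beta_t$ on it is the number of letters $i\pm1$ between those occurrences.

**Proposition 12.** *Let $\rho$ be a ladder representation of $GL_n(F)$, and define $\chi_\rho$ with $\nu=0$. Then*
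$$c(i_{1!}\rho)\simeq\chi_\rho\otimes\mathcal O_{\mathbb V}\,[\operatorname{codim}O_\rho].$$

*Proof.* In $t_\rho$, consecutive occurrences of $i$ are separated by exactly one $i+1$ and one $i-1$. So the weight
$$\chi=\det\mathbb V^*-\beta_{t_\rho}+2\rho_S$$
is a character of $S$. Evaluate it at the first occurrence of $i$. The exponent of $\det V_i$ is the number of segments starting at $i+1$, minus the number ending at $i-1$. Thus $\chi=\chi_\rho$.

The elements of $\mathrm{wt}(\chi\otimes\mathcal O_{\mathbb V})$ are the weights of $\chi\otimes\wedge^\bullet\mathfrak s^*$. They are at most
$$\chi+2\rho_S=w_0(\det\mathbb V^*-\beta_{t_\rho}).$$
This is a weight of $\wedge^\bullet\mathbb V^*$, hence it is $\le_t\beta_t$ for every $t$. By Corollary 9, $\chi\otimes\mathcal O_{\mathbb V}=c(i_{1!}A)$ for some complex $A$.

We compute $R\mathrm{Hom}(P_t,A)$ from Theorem 3 and (7). The line bundle $\chi\otimes\omega_f$ has weight $\beta_t-\beta_{t_\rho}\ge_t0$. So $R\mathrm{Hom}(P_t,A)$ is computed by the $T$-invariants of
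$$(\beta_t-\beta_{t_\rho})\otimes\wedge^\bullet\mathfrak n^*\otimes\mathrm{Sym}(\mathbb V_t^*)\otimes\wedge^\bullet(\mathfrak s/\mathfrak b)\otimes\mathrm{Sym}(\mathbb V/\mathbb V_t).$$
All four generating spaces have weights $>_t0$. The result is therefore zero unless $\beta_t=\beta_{t_\rho}$, that is, unless $\mathbb V_t=\mathbb V_{t_\rho}$. In that case it is one-dimensional, it lies in the summand $l=0$, and it has degree $v_0-\tilde v$. This degree is the same for all such $t$.

These words are the ones in which each pair of letters $i,i+1$ is interlaced as in $t_\rho$. By [KL], they are exactly the words with $\mathrm{Hom}(P_t,\rho)\ne0$, and each has multiplicity one. Lemma 11 shows that $A$ is a shift of $\rho$.

Finally, by Proposition 10 and Lemma 11, the class just found lies in $\chi\otimes\mathrm{gr}_m\mathscr M_\rho$ for some $m$. Since $l=l_0+m=0$ and $l_0\ge0$, we have $m=0$. So its degree is $\operatorname{codim}O_\rho$. ∎

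## Part IV. Application to Rapoport–Zink spaces of EL type

### 4.1. The main theorem

*Proof of Theorem 1.* Regard $r_\mu$ as a $W_E$-equivariant vector bundle on $X_n$. The identification of Rapoport–Zink spaces with shtuka spaces [SW, Lecture 24], together with [FS, §IX.3], gives
$$\mathbf H^k(\rho)=H^k\big(i_1^*(r_\mu\star i_{b!}\rho)\big).$$
For the passage from $\mathbb Q_p$ to $F$, see [FS, §IX.6]. In particular, all constituents have semisimplified parameter $\varphi$.

By Lemma 1, the twist by $\prod(\det V_i)^{\nu\dim\sigma_i}$ commutes with products. It sends the $i_{1!}P_t$ to projective generators of the completed block of $J_b$. It is therefore an exact equivalence of blocks, compatible with parabolic induction and with the transfer of supercuspidals. So it preserves Langlands data, and Proposition 12 gives
$$c(i_{b!}\rho)\simeq\chi_\rho\otimes\mathcal O_{\mathbb V}[\operatorname{codim}O_\rho].$$

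On $\mathbb V$, the bundle $r_\mu$ carries the Weil–Deligne structure $(r_\mu\circ\varphi,\,dr_\mu(N))$. Theorem 3 and Proposition 10 now give
$$\mathrm{Hom}(P_t,\mathbf H^k(\rho))\simeq\bigoplus_{k=\dim O_\rho-\dim O_\pi+2m}\Big((r_\mu\otimes\chi_\rho\otimes\mathrm{gr}_m\mathscr M_\pi)^S\Big)^{\oplus n_{\pi,t}}.$$
By Lemma 11, the left side is $\bigoplus_\pi\mathbf H^k(\rho)[\pi]^{\oplus n_{\pi,t}}$. Compare the multiplicities of each indecomposable Weil–Deligne representation on the two sides. The linear independence in Lemma 11 then isolates each $\pi$. ∎

### 4.2. Computing the multiplicities

Put $n_{\pi,t}(v)=\sum_j\dim H^j_{\pi,t}\,v^j$. These polynomials are invariant under $v\mapsto v^{-1}$. They are the coefficients of the monomial $t$ in Lusztig's canonical basis [Lu]. Put also
$$\mathsf P_\pi(v)=\sum_mv^{\operatorname{codim}O_\pi+2m}\,[\mathrm{gr}_m\mathscr M_\pi].$$
Taking the Euler characteristic of each summand of (7) gives
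$$\sum_\pi n_{\pi,t}(v)\,\mathsf P_\pi(-v)=\mathrm{Ind}_B^S\Bigg[\prod_{\gamma\in\mathfrak s/\mathfrak b}\frac{1-v^2e^\gamma}{-ve^\gamma}\prod_{\gamma\in\mathbb V/\mathbb V_t}\frac{-ve^\gamma}{1-v^2e^\gamma}\prod_{\gamma\in\mathbb V_t}\frac1{1-e^{-\gamma}}\Bigg].\tag{8}$$
The products run over weights, the denominators are expanded as geometric series, and $\mathrm{Ind}$ is given by Weyl's character formula. By Lemma 11, this system determines all the $\mathsf P_\pi$. It therefore determines the class of each $\mathbf H^k(\rho)$.

**Example.** Let $n=[F:\mathbb Q_p]=2$, let both $p_\tau$ equal $1$, and let $\rho$ be trivial. Then $\mathbb V$ is a line, $\mathscr M_{\mathrm{St}}=\Lambda[N]$, and $\mathrm{gr}_m\mathscr M_{\mathbf 1}=\Lambda\cdot N^{-1-m}$. Theorem 1 gives $\mathrm{St}$ in degree $-1$, the trivial representation twice in degree $0$, and the trivial representation once in degree $2$. After the shift by $d=2$, this is the compactly supported cohomology of the complement of $\mathbb P^1(F)$ in $\mathbb P^1\times\mathbb P^1$.

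### 4.3. Representations that are not ladders

*Proof of Theorem 2(1).* Put $\mathcal G=c(i_{1!}\rho)$. The groups in question are the cohomology groups of $i_1^*((V'\boxtimes V)\star i_{1!}\rho)$. If $\rho$ is a ladder, Proposition 12 shows that each partial Frobenius acts through $\varphi$, hence semisimply.

Conversely, assume semisimplicity. Take $V'=\mathrm{std}$ and apply $\mathrm{Wh}$. The unipotent part of the first Frobenius is $1+x$, so $x$ vanishes on $(\mathrm{std}\otimes V\otimes H^k\mathcal G)^S$ for all $V$ and $k$. Hence $\mathcal G$ is supported on $x=0$. Its derived restriction to $N=0$ is then finite-dimensional.

Let $t$ be the reverse of $t_\rho$, and refine $\le_t$ by a generic linear form. The top weight $\xi$ of that restriction is dominant. By the Koszul complex for $\mathfrak s$, the top element of $\mathrm{wt}(\mathcal G)$ is $\xi+2\rho_S$.

On the other hand, the two adjunctions for parabolic induction give $R\mathrm{Hom}(\rho,P_t)\ne0$. Since $\mathcal G$ is built from the $\Delta_{t',0}$, Lemma 7 shows that the top element of $\mathrm{wt}(\mathcal G)$ is $\beta_t$. So $\beta_t-2\rho_S$ is dominant. This means that consecutive occurrences of a letter $i$ in $t_\rho$ are separated by at least two letters $i\pm1$.

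Suppose $\rho$ is not a ladder. Then there are consecutive segments $[i,j]$ and $[i',j']$ on one cuspidal line with $i=i'$ or $j\le j'$. In the first case, the two occurrences of $i$ in them are separated by at most one such letter. In the second case, the same holds for $j$. This is a contradiction. ∎

*Proof of Theorem 2(2).* Take $\varphi=\sigma_0\oplus\sigma_1^{\oplus2}\oplus\sigma_2$ with $\dim\sigma_0=1$, and $t=(1,0,2,1)$. Consider the open subset of $Y$ where both components of $N$ are non-zero and $x_1$ is not scalar.

There $x_0$ and $x_2$ are eigenvalues of $x_1$. So this open subset is smooth over the node $yz=0$, where
$$y=x_0+x_2-\mathrm{tr}\,x_1,\qquad z=x_0-x_2.$$
On it, $\Delta_{t,0}=\mathcal O/y$.

Localize at a generic point of the fibre over $\varphi$ in this open subset. Exactly one summand $c(i_{1!}P_\pi)$ of $\Delta_{t,0}$ survives. For every irreducible $\rho$, the complex $c(i_{1!}\rho)$ acquires finite length.

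Let $\mathcal G$ be any complex of finite length there. For large $k$, the groups $\mathrm{Ext}^k(\mathcal O/y,\mathcal G)$ are 2-periodic, and they have equal lengths in the two parities. Indeed this holds for the residue field, and the difference of the lengths is additive.

By Nakayama's lemma, these groups are non-zero for $\mathcal G=\Delta_{t,0}\otimes_Z^L\Lambda$. Hence they are non-zero for $\mathcal G=c(i_{1!}\rho)$, for some irreducible $\rho$. So two consecutive modules $\mathrm{Ext}^k_R(c(i_{1!}P_\pi),c(i_{1!}\rho))$ are non-zero.

By Theorem 3, these modules depend only on the local model, and not on $F$. The scalars in $S$ act trivially on them. So for large $h$, both have non-zero $S$-invariants after tensoring with $(\mathrm{std}\otimes\mathrm{std}^*)^{\otimes h}$. Take $[F:\mathbb Q_p]=2h$, with half of the $p_\tau$ equal to $1$ and half equal to $3$. Then $J_b=GL_4(F)$, and $r_\mu\otimes\det^\nu$ is this tensor power. ∎

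### 4.4. Speculations

Nothing in this paragraph is proved. When $\pi$ is a representation of an arbitrary inner form, we expect $\mathscr M_\pi$ to be replaced by a Hodge module that is twisted-equivariant for a fractional power of the determinant. For unitary groups, one should look for the representations whose coherent sheaves are vector bundles on the Vogan variety.
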